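# Unique continuation fails for p-Laplace equations with smooth coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $n\ge3$ and let $p\neq2$ be close to $2$. We construct a $C^\infty$ Riemannian metric on $\mathbb R^n$ and a $p$-harmonic function for it whose support is a half-space. We do the same for the Euclidean equation $\Delta_pu=V|u|^{p-2}u$ with $V\in C^\infty$. Cauchy data therefore do not determine solutions of these equations. We also show that Hadamard's three-lines inequality fails for Euclidean $p$-harmonic functions.

## 1. Introduction

Kozlov–Maz'ya iteration, and its Landweber and conjugate gradient forms studied by Maxwell [12], reconstruct a solution of an elliptic equation from Cauchy data on part of the boundary. That theory is linear, but the glaciological problem motivating it involves the operator $\Delta_pu=\operatorname{div}(|\nabla u|^{p-2}\nabla u)$. Any reconstruction method presupposes that the data determine the solution. The basic form of this property is *weak unique continuation*: a solution that vanishes on an open set vanishes identically.

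The best previous results known to me are these.

- For $p=2$, unique continuation holds for Lipschitz metrics and bounded potentials [3]. In dimension $n\ge3$ it fails for Hölder coefficients (Pliś [17], Miller [15]).
- For $n=2$ it holds for every $p>1$. See Alessandrini [1], Bojarski–Iwaniec [4] and Manfredi [10] for $p$-harmonic functions, and Guo–Kar [7] for Lipschitz weights. Mercuri [13, 14] proved it for $|\Delta_pu|\le C(|u|^{p-1}+|\nabla u|^{p-1})$, in the plane and for axially symmetric solutions in every dimension.
- For $n\ge3$, Martio [11] gave counterexamples with $n$-Laplace growth and non-smooth coefficients. For smooth coefficients and $p\ne2$ the question was open. See [2, 6, 13, 14].

**Theorem 1.** *There is $\varepsilon_0>0$ such that the following holds for $n\ge3$ and $0<|p-2|<\varepsilon_0$.*

*(a) There are a $C^\infty$ Riemannian metric $\mathsf g$ on $\mathbb R^n$ and a weak solution $u\in C^1(\mathbb R^n)$ of $\operatorname{div}_{\mathsf g}(|\nabla u|_{\mathsf g}^{p-2}\nabla_{\mathsf g}u)=0$ whose support is a closed half-space.*

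*(b) There are a real $V\in C^\infty(\mathbb R^n)$ and a weak solution $u\in C^1(\mathbb R^n)$ of $\Delta_pu=V|u|^{p-2}u$ whose support is a closed half-space.*

*Both $\mathsf g-I$ and $V$ are supported in a slab and can be made arbitrarily small in any given $C^k$ norm.*

Thus $u$ and $0$ have the same Cauchy data on a hyperplane. By the results above, (b) is false if $n=2$ or $p=2$, and it shows that the symmetry hypothesis in [14] cannot be removed.

**Theorem 2.** *For the same $p$, there is a nonzero Euclidean $p$-harmonic function $u(t,x)$ on $\mathbb R\times\mathbb R^2$, doubly periodic in $x$, with $|u|\le Ce^{-t-c|t|}$ for some $c>0$. In particular, $M(t)=\sup_x|u(t,x)|$ satisfies no inequality $M(0)^2\le CM(t)M(-t)$.*

I do not settle unique continuation for the Euclidean equation $\Delta_pu=0$ itself, and I do not treat $p$ far from $2$. Theorem 1 shows that a proof for the Euclidean equation would have to use a property destroyed by $C^\infty$-small perturbations.

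**Method.** As in [15, 17], the solution passes through infinitely many decaying modes of increasing frequency. In the linear examples, rough coefficients drive the transitions. Here the nonlinearity drives them. Modes of nearly equal frequency interact through a system of ODEs that is not a gradient system, and it has a chain of heteroclinic orbits along which the frequency increases (§2). The PDE follows this chain over a time of order $T$ with a forcing of size $e^{-cT}$ (§§3–6). This is small enough to give smooth coefficients (§7).

It suffices to treat $n=3$ and add dummy variables. We write points as $(t,x)\in\mathbb R\times\mathbb R^2$ and put
$$\varepsilon=p-2,\qquad \mathcal N(u)=\frac{D^2u(\nabla u,\nabla u)}{|\nabla u|^2},\qquad\text{so that}\quad \Delta_pu=|\nabla u|^\varepsilon(\Delta u+\varepsilon\mathcal N(u)).$$

## 2. The amplitude system

A *mode* is a pair $(\omega_j,\kappa_j)$ consisting of a unit vector of $\mathbb R^2$ and a real *detuning*. Its frequency will be about $1+\varepsilon(\kappa_j+\frac12)$. Repetitions are allowed. Given $\ell$ modes and $a\in\mathbb R^\ell\setminus\{0\}$, put
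$$Z=(Z_0,Z')=\sum_j a_j(P_j,Q_j\omega_j)\in\mathbb R\times\mathbb R^2,\qquad (P_j,Q_j)=(\cos X_j,-\sin X_j),$$
where the $X_j$ are independent uniform angles. Let $\mathbb E_j$ denote expectation when $(P_j,Q_j)$ is instead uniform in the unit disc. Define
$$g_j(a)=\tfrac12\,\mathbb E_j\frac{Z_0^2-(\omega_j\cdot Z')^2}{|Z|^2}.$$
The divergence theorem in the disc gives
$$a_jg_j(a)=\mathbb E\big[\log|Z|\,(Z_0P_j-Q_j\,\omega_j\cdot Z')\big].\tag{1}$$
Conditioning on all modes but the largest gives
$$\mathbb P(|Z|<r)\le C(\ell)\,r/|a|.\tag{2}$$
Hence $g_j$ is continuous in $(a,\omega)$, and differentiating (1) shows that $a_jg_j$ is $C^1$ in $a$. Also $|g_j|\le\frac12$, and $g_j$ is homogeneous of degree zero and even in each $a_i$ and each $\omega_i$.

On the unit sphere consider
$$\dot a_j=r_j(a)a_j,\qquad r_j=g_j-\kappa_j+\lambda,\qquad \lambda(a)=\sum_i a_i^2(\kappa_i-g_i).\tag{3}$$
Where $a_j=0$, the $j$th direction splits off from the linearization, with coefficient $r_j$.

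Let $a^\pm$ be equilibria with supports $S^\pm$. A *link* from $a^-$ to $a^+$ is an orbit joining them in the sphere of $\mathbb R^{S^-\cup S^+}$. We require that, within that sphere, both equilibria are hyperbolic and the unstable and stable manifolds meet transversally along the orbit. Necessarily
$$r_j(a^-)>0\ \ (j\in S^+\setminus S^-),\qquad r_j(a^+)<0\ \ (j\in S^-\setminus S^+).\tag{4}$$

**Proposition 3.** *There are $\ell$ modes with $\kappa_\ell>\kappa_1$, and equilibria $a^0,\dots,a^R$ with a link from each to the next, such that $a^0$ has support $\{1\}$, $a^R$ has support $\{\ell\}$, and each mode belongs to a nonempty consecutive run of the supports.*

Notation introduced in the proof is local to it.

### Step 1. A Gaussian limit

For $k=(k_0,k')\in\mathbb R\times\mathbb R^2$ and $\zeta\in\mathbb R^2=\mathbb C$, put
$$K=(k_1+ik_2)^2,\qquad \rho_\zeta=k_0^2+\tfrac12|k'|^2+\tfrac12\zeta\cdot K,\qquad [f]=\frac3{8\pi}\,\mathrm{p.v.}\!\int_{\mathbb R^3}\frac{f(k)}{|k|^5}\,dk.$$
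If $\zeta=\omega^2$, then $\rho_\zeta=k_0^2+(\omega\cdot k')^2$. In terms of Bessel functions, let
$$j_0(x)=J_0(\sqrt x)=1-\tfrac x4+\cdots,\qquad j_1(x)=-4j_0'(x)=1-\tfrac x8+\cdots.$$
These give the characteristic functions of the circle and the disc. A harmonic quadratic form $Y$ satisfies $Y(z)/|z|^2=-2[Y(k)e^{ik\cdot z}]$. With $\zeta_i=\omega_i^2$, it follows that
$$g_j=\Big[(\rho_{\zeta_j}-2k_0^2)\,j_1(a_j^2\rho_{\zeta_j})\prod_{i\ne j}j_0(a_i^2\rho_{\zeta_i})\Big].\tag{5}$$

A *cluster* $J$ consists of $M$ identical modes, each of amplitude $\sqrt{y_J/M}$. We call $y_J$ its *share*. Consider at most four clusters and one single mode, the *engine*, with $\zeta=\mathbf e=(1,0)$ and amplitude $\sqrt s$. The shares satisfy $s+\sum y_J=1$. Put $m=s\mathbf e+\sum y_J\zeta_J$. We always keep $(m,s)$ near $(0,0)$.

As $M\to\infty$, (5) converges to $G(\zeta_J)$ for a cluster and to $g_e$ for the engine, where
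$$\mu_i=e^{-(\rho_m-s\rho_{\mathbf e})/4}j_i(s\rho_{\mathbf e}),\qquad G(\zeta)=[(\rho_\zeta-2k_0^2)\mu_0],\qquad g_e=[(\rho_{\mathbf e}-2k_0^2)\mu_1].$$
The convergence is $C^1$ in the shares, by dominated convergence. Indeed, all derivatives of $j_0$ are bounded on $[0,\infty)$, $|j_0(x)|\le(1+cx)^{-1/4}$, and $\sum y_J\rho_{\zeta_J}\ge c|k|^2$. The limit of (3) is
$$\dot y_J=2y_J(G(\zeta_J)-\kappa_J+\lambda),\qquad \dot s=2s(g_e-\kappa_e+\lambda).\tag{6}$$

Define smooth functions of $(m,s)$ by
$$W=4[\mu_0-e^{-\rho_0/4}],\qquad \Pi=\nabla_mW,\qquad \gamma=g_e-G(\mathbf e),\qquad \Xi=2[k_0^2(\mu_1-\mu_0)].$$
Differentiation gives
$$G(\zeta)=G(0)-\Pi\cdot\zeta,\qquad W_s=[\rho_{\mathbf e}(\mu_0-\mu_1)],\qquad \gamma+W_s=-\Xi.\tag{7}$$

We have $\mu_1-\mu_0=\frac s8\rho_{\mathbf e}e^{-\rho_m/4}+O(s^2)$. For a quartic form $f$ we have $[fe^{-\rho_m/4}]=3\operatorname{av}(f/\rho_m)$, where $\operatorname{av}$ is the mean over $S^2$. Thus $\gamma=s\gamma_1(m)+O(s^2)$ and $\Xi=s\Xi_1(m)+O(s^2)$, and with $H=D^2_mW(m,0)$,
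$$H=\tfrac3{16}\operatorname{av}\frac{K\otimes K}{\rho_m},\qquad \gamma_1=\tfrac38\operatorname{av}\frac{k_1^4-k_0^4}{\rho_m},\qquad \Xi_1=\tfrac34\operatorname{av}\frac{k_0^2\rho_{\mathbf e}}{\rho_m}.$$

On $S^2$, with azimuth $\varphi$ and $r=(1-k_0^2)/(1+k_0^2)$, we have $\rho_m=\frac12(1+k_0^2)(1+r\,m\cdot e^{2i\varphi})$. The $\varphi$-mean of $\rho_{\mathbf e}/\rho_m$ is $1+\frac{r^2}2(|m|^2-m\cdot\mathbf e)+O(|m|^3)$. Also
$$\operatorname{av}(|k'|^4/\rho_0)=2\pi-\tfrac{16}3=4\operatorname{av}(k_0^4/\rho_0).$$
Consequently, with $w=(3\pi-8)/16>0$ and some $w'>0$,
$$H=wI+O(|m|^2),\qquad \gamma_1(0)=\tfrac w2,\qquad \nabla\Xi_1=-w'(\mathbf e-2m)+O(|m|^2).\tag{8}$$

### Step 2. A closed loop that raises the detunings

A *state* is a tuple $(m,s,\nu,\lambda)$ with $|\nu|=1$. Let $\zeta_1,\zeta_2$ be the ends of the chord of the unit circle through $m^\flat=(m-s\mathbf e)/(1-s)$ in direction $\nu$. This determines shares $y_1,y_2>0$. The detunings $\kappa_J=\lambda+G(\zeta_J)$ and $\kappa_e=\lambda+g_e$ make these shares an equilibrium of (6).

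Call a path of states *reversible* if
$$d\kappa_J=-\Pi\cdot d\zeta_J\quad(J=1,2),\qquad s\,d\kappa_e=0.\tag{9}$$
The first condition says that a slightly displaced cluster grows at the same rate as the original one, to first order.

With $\beta=\lambda+G(0)$, the first condition is equivalent to $\nu\cdot d\Pi=0$ and $d\beta=m^\flat\cdot d\Pi$. The latter equation only determines $\lambda$. Given these two equations, $d\kappa_e=0$ means $(\mathbf e-m^\flat)\cdot d\Pi=d\gamma$. In particular, rotating $\nu$ with $(m,s,\lambda)$ fixed is reversible.

Put
$$\mathcal L=y_1\kappa_1+y_2\kappa_2+s\kappa_e+W=\beta-\Pi\cdot m+s\gamma+W.$$
Since $m^\flat-m=-s(\mathbf e-m^\flat)$, along a reversible path we have
$$d\mathcal L=(\gamma+W_s)\,ds=-\Xi\,ds.\tag{10}$$

For fixed $\nu$ near $(0,1)$, the equations $\nu\cdot d\Pi=0$ and $d\kappa_e=0$ form a smooth ODE for $m(s)$. At $s=0$ its velocity $v_\nu$ satisfies
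$$\nu\cdot Hv_\nu=0,\qquad(\mathbf e-m)\cdot Hv_\nu=\gamma_1(m)>0.$$
So for distinct $\nu,\nu'$ near $(0,1)$, the vector $v_\nu-v_{\nu'}$ is nonzero and orthogonal to $H(\mathbf e-m)$.

Fix $m_*=(0,m_2)$ with $m_2>0$ small. By (8), $\nabla\Xi_1$ and $H(\mathbf e-m)$ are not parallel at $m_*$. We can therefore order $\nu,\nu'$ so that $\nabla\Xi_1\cdot(v_\nu-v_{\nu'})>0$ there.

Starting at $(m_*,0)$, follow three legs:

1. Raise $s$ to a small value $h$, using $\nu$.
2. Rotate $\nu$ to $\nu'$, staying near $(0,1)$.
3. Lower $s$ to $0$, using $\nu'$.

At level $s$, the values of $m$ on the first and third legs differ by $(s-h)(v_\nu-v_{\nu'})+O(h^2)$. By (10), $\mathcal L$ changes by
$$\Delta\mathcal L=\tfrac{h^3}6\,\nabla\Xi_1(m_*)\cdot(v_\nu-v_{\nu'})+O(h^4)>0.$$

Now keep $s=0$. Since $m\mapsto\Pi$ is a local diffeomorphism, we can return $\Pi$ to its initial value along a segment, after turning the chord perpendicular to that segment. Finally turn the chord back to $\nu$. These moves are reversible and preserve $\mathcal L$. At the end, the directions and shares have their initial values, and both cluster detunings have increased by $\Delta\mathcal L$.

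### Step 3. Replacing the loop by heteroclinic orbits

Parametrize the loop by $\sigma\in[0,2]$, with the three legs on $[0,1]$ and all corners at rational points. Let $y(\sigma)=(y_1,y_2,s)$. For a share vector $Y$, let $g^\sigma(Y)=(G(\zeta_1),G(\zeta_2),g_e)$, computed with the directions $\zeta_J(\sigma)$.

On the simplex, $dg^\sigma\cdot dY=-d\Pi\cdot dm+d\gamma\,ds$. At $m=s=0$ and $\zeta_{1,2}=(0,\pm1)$, (8) shows that this equals
$$-w\,(dy_1-dy_2)^2-\tfrac w2\,ds^2.$$
Without the engine it equals $-H(dm,dm)$, for any chord. Hence, in a fixed neighbourhood of $y(\sigma)$, with the engine omitted when $\sigma>1$,
$$(g^\sigma(Y)-g^\sigma(Y'))\cdot(Y-Y')\le-c|Y-Y'|^2.\tag{11}$$
In particular, equilibria there are linearly stable within their own support, with Lyapunov form $\sum dY_J^2/Y_J$.

*The equilibria.* Choose $B\ge1$ large, then $\mu>0$ small, and let $\theta\in[\frac32,2]$. Perturb the detunings to
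$$\kappa^\sigma_J=\kappa_J(\sigma)-\mu e^{B\sigma},\qquad\kappa^\sigma_e=\kappa_e(0)-\theta\mu.$$
By (11), there is a unique $Y^\sigma$ near $y(\sigma)$ solving the variational inequality
$$(g^\sigma(Y^\sigma)-\kappa^\sigma)\cdot(Y-Y^\sigma)\le0\quad\text{for all $Y$ in the simplex}.$$
It is an equilibrium. If $s^\sigma$ is its engine share and $\sigma\le1$, then (11) gives
$$c|Y^\sigma-y(\sigma)|^2\le\mu(\theta-e^{B\sigma})(s^\sigma-s(\sigma)).$$
So $|Y^\sigma-y(\sigma)|\le C\mu e^{B\sigma}$, with $C$ independent of $B$. Also $s^1=0$, while $s^\sigma>0$ when $e^{B\sigma}<\theta$. (At $\sigma=0$, note that $y(0)$ violates the variational inequality.) For small $\mu$, therefore, $s^\sigma$ can vanish only near the end of the third leg.

Take a mesh of very small step $\delta$ containing the corners. From the first mesh point with $s^\sigma=0$ onward, discard the engine and define $Y^\sigma$ using the two clusters alone. The bound on $|Y^\sigma-y(\sigma)|$ persists, because $s(\sigma)\le C\mu e^{B\sigma}$ from then on. By excluding finitely many $\theta$, we make the engine's growth rate strictly negative at the point where it is discarded.

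*The orbits.* Consider (6) with the two old clusters of $\sigma$, the two new clusters of $\sigma+\delta$, and the engine if it is present at $\sigma$. Let $Y$ be obtained by adding corresponding old and new shares. We use the relative entropy $D=\sum Y^*_J\log(Y^*_J/Y_J)$, the usual Lyapunov function for replicator equations [8]. By (11) and the variational inequality,
$$\dot D=2(Y-Y^*)\cdot\big(g^\sigma(Y)-\kappa^\sigma+O(\delta)\big)\le-c|Y-Y^*|^2+C\big(\delta^2+|Y^*-Y^\sigma|^2\big).$$
Here all species present at $\sigma$ have equal rates at $Y^\sigma$. Take $Y^*=Y^\sigma$ if $s^\sigma\ge\sqrt\delta$. Otherwise take a point within $O(\sqrt\delta)$ of $Y^\sigma$ with no engine share. In both cases $D\le C\sqrt\delta$ wherever $\dot D\ge0$. Since $D\ge c|Y-Y^*|^2$, an orbit leaving $Y^\sigma$ satisfies $|Y-Y^\sigma|=O(\delta^{1/4})$ for all time.

By (7) and (9), the rate of each new cluster then exceeds that of the corresponding old cluster by at least
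$$\delta\big((B-C)\mu e^{B\sigma}-O(\delta^{1/4})\big)>0.$$
So $Y^\sigma$ is hyperbolic, and an orbit leaves it with both new shares positive. Along this orbit the old shares decay exponentially. With $Y^*=Y^{\sigma+\delta}$, the same computation gives $\dot D\le-c|Y-Y^*|^2$ up to an integrable error. Thus the orbit converges to $Y^{\sigma+\delta}$, which is a hyperbolic sink.

At $\sigma=0$ we insert one more orbit, to create the engine. At $y(0)$ the engine has rate $(\theta-1)\mu>0$. The same entropy argument, first with $Y^*=y(0)$ and then with $Y^*=Y^0$, joins $y(0)$ to the sink $Y^0$.

We now have a finite chain from a two-cluster equilibrium to a copy of it. Its detunings have increased by $\Delta\mathcal L-\mu(e^{2B}-1)>0$.

### Step 4. Finite clusters and the two ends

Orbits from hyperbolic equilibria to hyperbolic sinks persist under $C^1$ perturbations. So for large fixed $M$ the chain exists for (3), in the subspace where the amplitudes within each cluster are equal.

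It remains to consider variations with zero sum within a cluster $J$. By permutation symmetry they satisfy a scalar equation $\dot z=(r_J+2a_J^2c_J)z$. Here $c_J$ is the limit of $(g_i-g_j)/(a_i^2-a_j^2)$ at equal amplitudes, for two modes $i,j$ of the cluster. By (5),
$$c_J\longrightarrow\tfrac18[(\rho_{\zeta_J}-2k_0^2)\rho_{\zeta_J}\mu_0]\qquad(M\to\infty),$$
which is close to $w/2>0$. The scalar coefficient therefore has a positive limit at $-\infty$ and a nonzero limit at $+\infty$. These variations are tangent to the unstable manifold, and the symmetric variations are tangent to the stable manifold. Hence all our orbits are links.

Repeat the chain many times, with fresh modes. At the start, add a mode $1$ whose detuning is $2$ more than the larger initial cluster detuning. Since $|g_j|\le\frac12$, the ratios $a_j/a_1$ grow at rate at least $1$. A symmetric orbit through a point near the initial equilibrium, with $a_1>0$, tends forward to that equilibrium and backward to the pure mode $1$. The latter is a source, so this orbit is a link.

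Likewise, at the end add a mode $\ell$ whose detuning is $2$ less than the smaller final cluster detuning. The pure mode $\ell$ is a sink and receives a link. These two additions lose a fixed amount of detuning, so enough repetitions give $\kappa_\ell>\kappa_1$. ∎

## 3. Shadowing the chain

Fix the data of Proposition 3. Link $i$ joins $a^{i-1}$ to $a^i$. Let mode $j$ take part in the links $i_j^-\le i\le i_j^+$, with the conventions $i_1^-=-\infty$ and $i_\ell^+=+\infty$. For large $T$, put
$$I_j(\theta)=[(i_j^--\theta)T,\ (i_j^++\theta)T],\qquad I_j=I_j(\tfrac18).$$

Let $D=1+\max_{j,a}|r_j(a)|$. Choose smooth nonincreasing functions $d_j(\tau)$ equal to $0$ on $I_j(\frac14)$, to $D$ on the left of $I_j(\frac13)$, and to $-D$ on its right. Take their derivatives bounded uniformly in $T$. These controls act only on modes that are not in use.

Given $\delta>0$, replace each link by a smooth curve in the same sphere that is $\delta$-close in $C^1$ and equals the end equilibria outside a compact interval. Centre the $i$th curve at $iT$ and concatenate. For $T\ge T(\delta)$ this gives a curve $b(\tau)$ that is locally constant outside the intervals $|\tau-iT|<T/8$. We have $b_j=0$ outside $I_j$. By (4),
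$$r_j(b)+d_j\ge c_0\ \text{ on the left of }I_j,\qquad r_j(b)+d_j\le-c_0\ \text{ on its right}.\tag{12}$$
The constants $c_0>0$ and $C_0$ below are independent of $\delta$ and $T$.

**Lemma 4.** *Let $\delta$ be small and $T\ge T(\delta)$. For each continuous $e:\mathbb R\to\mathbb R^\ell$ with $|e|\le\delta$, the equation*
$$\dot a=\operatorname{pr}_{a^\perp}\Big(\big((g_j(a)-\kappa_j+d_j)a_j\big)_j+e\Big)$$
*has a solution on the unit sphere with $|a-b|\le C_0\delta$. It depends continuously on $e$ for locally uniform convergence.*

*Proof.* Add $(1-|a|)a$ to the field. Any global solution that stays near the sphere then lies on it. Let $\mathcal D$ be the linearized operator along $b$, with $e=0$. Cover $\mathbb R$ by two kinds of intervals.

- On $|\tau-iT|\le T/4$, the operator $\mathcal D$ is, up to an error tending to zero with $\delta$, the direct sum of the variational operator of link $i$ and scalar operators with $|r_j+d_j|\ge1$.
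- On the intervals complementary to $|\tau-iT|<T/8$, it is the direct sum of a constant hyperbolic block and scalar operators satisfying (12).

Each model operator extends to $\mathbb R$ with a right inverse $\mathcal R_\nu$ whose kernel is $O(e^{-c|\tau-\tau'|})$. For a link this follows from the exponential dichotomies on the two half-lines [16]. Transversality lets us choose the complement of the stable space inside the unstable space, and conversely.

Take subordinate cutoffs with $\sum\chi_\nu^2=1$ and $\chi_\nu'=O(1/T)$. Then $\mathcal D\sum\chi_\nu\mathcal R_\nu\chi_\nu$ is close to the identity on bounded functions. So $\mathcal D$ has a uniformly bounded right inverse, and the contraction principle gives $a$. The same estimates hold in the norm $\sup e^{-c'|\tau|}|\cdot|$ for small $c'>0$, which gives continuity in $e$. ∎

## 4. A lattice and a linear estimate

Parameters are chosen in the order $\delta,\eta,\varepsilon$, each small in terms of the previous ones. The number $T\ge T(\delta)$ stays arbitrary. Constants $c,C$ may depend on $\delta$, but not on $\eta,\varepsilon,T$. Put
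$$N=\eta/|\varepsilon|,\qquad \operatorname{d}(\xi)=\big||\xi|-1\big|.$$

**Lemma 5.** *There are rationally independent unit vectors $\tilde\omega_j$, as close as we wish to $\pm\omega_j$, and $c_1>0$, with the following property. For small $\eta$ and all sufficiently small $\varepsilon\ne0$, there are a lattice $\Lambda\subset\mathbb R^2$, points $\xi_j\in\Lambda$ and vectors $h_j\in\mathbb R^2$ such that:*

1. *$\xi_j\to\tilde\omega_j$ and $|\xi_j|=1+\varepsilon(\kappa_j+\frac12+o(1))$ as $\varepsilon\to0$.*
2. *Every $\xi\in\Lambda'=\Lambda\setminus\{\pm\xi_1,\dots,\pm\xi_\ell\}$ has $\operatorname d(\xi)\ge c_1/N$, and at most $CNr(1+r)$ of these points have $\operatorname d(\xi)\le r$.*
3. *$e^{i\xi_i\cdot h_j}=1$ for $i\ne j$, and $|e^{i\xi_j\cdot h_j}-1|\ge c_1$.*

*Proof.* Take distinct primes $q_j$ and a large transcendental $L$. For integers $0\le l<L$, put $x_l=\sqrt{1-l^2/L^2}$. These numbers are rationally independent, because the algebraic functions $\sqrt{1-l^2z}$ are linearly independent.

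Choose integers $0<l_j<L$ divisible by every $q_i$ except $q_j$, and signs $\sigma_j$, so that $\tilde\omega_j=(\sigma_jx_{l_j},l_j/L)$ is close to $\pm\omega_j$. With $\beta=1/(4L)$, set
$$\Lambda=\Big\{\Big(\frac{k+l\beta}{N'},\frac lL\Big):k,l\in\mathbb Z\Big\},\qquad h_j=\Big(0,\frac{2\pi L}{q_j}\Big),\qquad \theta_j=\frac{\varepsilon N(\kappa_j+\frac12)}{\sigma_jx_{l_j}}=O(\eta).$$

By Kronecker's theorem, the flow $N'\mapsto(N'x_l)_l\bmod1$ visits every open set with bounded gaps. So we can choose $N'=(1+o(1))N$ such that, modulo $1$,
$$\sigma_jN'x_{l_j}=l_j\beta-\theta_j+o(1),\qquad N'x_l=\tfrac12+o(1)\ \text{ for all other }l.$$
Row $l_j$ then contains the point $\xi_j=\tilde\omega_j+((\theta_j+o(1))/N',0)$. This gives (1) and (3) of the lemma.

Apart from $\pm\tilde\omega_j$, every intersection of a row with the unit circle is at distance at least $1/(4LN')$ from the lattice points of that row. Only finitely many rows meet the circle, and they meet it transversally. This gives the remaining assertion. ∎

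We choose the $\tilde\omega_j$ within $\delta$ of $\pm\omega_j$, and so close that the corresponding rates satisfy $|\tilde g_j-g_j|\le\delta/2$. All functions are now periodic in $x$ with frequencies in $\Lambda$, and $\langle\cdot\rangle$ denotes the mean in $x$. By Weyl's criterion, the phases $X_j=\xi_j\cdot x$ become independent and uniform as $\varepsilon\to0$.

A *weight* is a positive function $\mathsf w(t)$ with $|(\log\mathsf w)'+1|\le c_1/(2N)$. A bound $C|\varepsilon|$ suffices when $\eta$ is small. Given a weight, we use the norms
$$\|f\|_X=\sup_{(t,x)}\ \|f\|_{X(B_1(t,x))}/\mathsf w(t).$$
Fix a radial $\varphi\in C_c^\infty(B_1)$ with integral $1$, and put
$$\alpha_j[v](t)=\big\langle e^{-i\xi_j\cdot x}(1-|\xi_j|^{-1}\partial_t)(\varphi*v)\big\rangle.$$

**Lemma 6.** *There is a real linear operator $\mathcal G$, independent of the weight and preserving evenness in $x$, such that*
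$$\|\mathcal Gf\|_{W^{2,4}}\le CN\|f\|_{L^4},\qquad\|\mathcal G(f_0+\operatorname{div}f_1)\|_{W^{1,3/2}}\le CN\|(f_0,f_1)\|_{L^{3/2}}.$$
*For such right-hand sides $f$, a real $v$ with $\|v\|_{L^1}<\infty$ solves $\Delta v=f$ if and only if*
$$v=\operatorname{Re}\sum_j\alpha_je^{i\xi_j\cdot x}+\mathcal Gf,\qquad \alpha_j'=-|\xi_j|\alpha_j-|\xi_j|^{-1}\langle e^{-i\xi_j\cdot x}\varphi*f\rangle.\tag{13}$$
*In that case $\alpha_j=\alpha_j[v]$.*

*Proof.* Let $E$ be the fundamental solution of $\Delta$. By the mean value property, $E_0=E-E*\varphi$ has compact support. We have $v=\varphi*v+E_0*f$. The last term satisfies both estimates by Calderón–Zygmund theory.

The Fourier coefficients of $\varphi*v$ solve $y''-|\xi|^2y=(\varphi*f)_\xi$. We solve these equations by convolution in $t$ with the kernels
$$-\frac{e^{-|\xi||r|}}{2|\xi|}\quad(\xi\in\Lambda',\ |\xi|>1),\qquad 1_{r<0}\frac{\sinh|\xi||r|}{|\xi|}\quad(\xi\in\Lambda',\ |\xi|<1),$$
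and with $-1_{r<0}\,e^{-|\xi||r|}/(2|\xi|)$ for $\xi=\pm\xi_j$. Define $\mathcal Gf$ as $E_0*f$ plus the resulting series.

For $\xi\in\Lambda'$, no nonzero homogeneous solution is $O(\mathsf w)$. For $\xi=\pm\xi_j$, the kernel gives the component $\frac12(y+y'/|\xi|)$, and the other component is described by the ODE in (13). This proves the equivalence.

After conjugation by $\mathsf w$, the kernels are $O(e^{-|r|})$ for $\pm\xi_j$ and $O(e^{-\operatorname d(\xi)|r|/4})$ on $\Lambda'$. Lemma 5 gives
$$\Big(\sum_{\xi\in\Lambda'}\frac{e^{-\operatorname d(\xi)|r|/2}}{(1+|\xi|^2)^2}\Big)^{1/2}\le C\sqrt{N/|r|}\;e^{-c|r|/N}.$$
The integral of the right side is $O(N)$. Apply Cauchy–Schwarz and Parseval to $(1-\Delta_x)\varphi*f$. This bounds the series by $CN\mathsf w$ times the norm of the data. Its derivatives obey the same bound, since they fall on $\varphi$. ∎

## 5. A solution with localized forcing

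Write $\phi_a(x)=\sum a_j\cos(\xi_j\cdot x)$. Fix a smooth $\chi\ge0$ that vanishes on $[-\frac14,\frac14]$ and equals $1$ outside $[-\frac12,\frac12]$. Put
$$\Theta(t,x)=\frac{\chi(\phi_{b(\varepsilon t)}(x))}{\mathbb E\,\chi\big(\sum_j b_j(\varepsilon t)\cos X_j\big)}.$$
The denominator is bounded below, because the sum is bounded and has mean square $\frac12$. For a real vector $\alpha(t)$ with $A=|\alpha|$, define the horizontal field
$$\mathbf F=2\varepsilon A^\varepsilon\,\Theta\,\nabla_x\sum_jd_j(\varepsilon t)\,\alpha_j\cos(\xi_j\cdot x).$$

**Proposition 7.** *There is a weak solution $u\in W^{2,4}_{\rm loc}(\mathbb R^3)$ of $\Delta_pu=\operatorname{div}\mathbf F$, periodic and even in $x$, where $\alpha=\alpha[u]$. It satisfies*
$$\alpha_j'=-\alpha_j+\varepsilon\big((g_j(\alpha)-\kappa_j+d_j(\varepsilon t))\alpha_j+Ae_j\big),\qquad|e|\le\delta,\qquad|\alpha/A-b(\varepsilon t)|\le C_0\delta,\tag{14}$$
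$$\|u-e^{t_0-t}\phi_{\alpha(t_0)}\|_{W^{2,4}(B_1(t_0,x_0))}\le C\eta A(t_0)\quad\text{for all }(t_0,x_0).\tag{15}$$

*Proof.* Let $\mathcal K$ be the set of pairs $(e,h)$ such that:

- $e(t)$ is $C_2$-Lipschitz and $|e|\le\delta$;
- $h(t,x)$ is periodic and even in $x$, with $L^4$ norm at most $C_1$ on every unit ball.

With locally uniform convergence for $e$ and weak local convergence for $h$, this set is compact and convex.

Given $(e,h)$, apply Lemma 4 with $\tau=\varepsilon t$ and solve the scalar equation for $A$ with $A(0)=1$. This gives $\alpha$ satisfying (14). Then $A$ is a weight, $\alpha'=-\alpha+O(\varepsilon A)$ and $\alpha''=\alpha+O(\varepsilon A)$. Set
$$u=\phi_{\alpha(t)}+\varepsilon\,\mathcal G(Ah).$$
Lemma 6 gives (15). Since $W^{2,4}\subset C^{1,1/4}$, for small $\eta$ we have
$$|u|\ge A/8\quad\text{and}\quad|\nabla u|\ge A/8\qquad\text{on }\operatorname{supp}\Theta.\tag{16}$$

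For small $\varrho>0$, define $(e^*,h^*)$ by
$$Ah^*=-\frac{D^2u(\nabla u,\nabla u)}{|\nabla u|^2+\varrho A^2}+\varepsilon^{-1}|\nabla u|^{-\varepsilon}\operatorname{div}\mathbf F,$$
$$Ae_j^*=\Big(\frac{1-|\xi_j|}\varepsilon-g_j+\kappa_j-d_j\Big)\alpha_j-|\xi_j|^{-1}\langle\cos X_j\ \varphi*(Ah^*)\rangle.$$
By (15), $h^*$ satisfies the required bound for a suitable $C_1$. Then $e^*$ satisfies the required Lipschitz bound for a suitable $C_2$. Here $\eta$ is taken small after $C_1$ and $C_2$.

To bound $|e^*|$, we first compute with independent phases and directions $\tilde\omega_j$. For $\phi=\sum a_j\cos X_j$ we have $\Delta\phi=-\phi$, $Z=(\phi,\nabla\phi)$, and
$$e^t\mathcal N(e^{-t}\phi)=\phi+\nabla\phi\cdot\nabla\log|Z|.$$
Integration by parts and (1) give
$$\mathbb E[\cos X_j\ e^t\mathcal N(e^{-t}\phi)]=(\tfrac12+\tilde g_j)a_j.$$

Now use (15) and equidistribution. By (2) and Hölder's inequality, the set $|Z|<rA$ contributes at most $(Cr^{3/4}+o(1))A$. Off that set, the quotient in $h^*$ is continuous in $\nabla u$ and linear in $D^2u$. In the limit, convolution with $\varphi$ does not change the coefficient of $e^{-t}\cos X_j$, by the mean value property. Finally, $\Theta$ is independent of $X_i$ whenever $d_i\ne0$, and it has expectation $1$. Therefore
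$$-\langle\cos X_j\ \varphi*(Ah^*)\rangle=(\tfrac12+\tilde g_j+d_j)\alpha_j+o(1)A,$$
uniformly as $\eta,\varepsilon,\varrho$ become small. Thus $e_j^*=(\tilde g_j-g_j)\alpha_j/A+o(1)$, and $|e^*|\le\delta$.

The map $(e,h)\mapsto(e^*,h^*)$ is continuous, because convergence in $\mathcal K$ gives weak local convergence of $D^2u$ and locally uniform convergence of $\nabla u$. The Schauder–Tychonoff theorem gives a fixed point. At a fixed point (13) holds, so $\Delta u=\varepsilon Ah$ and $\alpha=\alpha[u]$.

Let $\varrho\to0$ along a sequence for which the fixed points converge in $\mathcal K$. The limit solves $\Delta_pu=\operatorname{div}\mathbf F$ where $\nabla u\ne0$. Since $\alpha=\alpha[u]$, all derivatives of $\alpha$ are $O(A)$, and $\mathbf F$ is smooth. By Schauder theory, $u$ is smooth off its critical set.

Near a critical point, $\mathbf F=0$ by (16). There $u$ is a viscosity solution in the sense of Juutinen–Lindqvist–Manfredi, in which only test functions with nonzero gradient are used. They proved that such solutions are weak solutions [9]. ∎

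**Proof of Theorem 2.** We have $\lambda(a^R)-\lambda(a^0)=\kappa_\ell-\kappa_1>0$, so some link has $\lambda(a^+)>\lambda(a^-)$. Apply §§3–5 to that link and its modes alone, with all $d_j=0$. Then $\mathbf F=0$, $\sup_x|u|\asymp A$, and
$$-A'/A=1+\varepsilon\lambda(b(\varepsilon t))+O(\varepsilon\delta),$$
with a constant independent of $\delta$. For small $\delta$ and either sign of $\varepsilon$, this rate is larger near $t=+\infty$ than near $t=-\infty$, by a fixed margin. A dilation makes an intermediate rate equal to $1$. ∎

## 6. The forcing is exponentially small

We will compare $u$ with its translates. The equation for the difference degenerates at critical points, so we first show that small gradients are rare.

**Lemma 8.** *There are $\theta,C>0$, independent of $\eta,\varepsilon,T$, such that $\int_B(|\nabla u|/A)^{-\theta}\le C$ for every unit ball $B$.*

*Proof.* Normalize $A=1$ at the centre of $B$. By (15) and (16), there is a fixed $r_0$ such that on each ball of radius $r_0$ either $|\nabla u|\ge c$ or $u$ is $p$-harmonic. Consider the second case, and let $Q$ be the concentric cube of side $r_0/100$.

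For $z\in Q$, let $H(r)$ be the root mean square of $|\nabla u|$ on $B_r(z)$. The functions $e^{-t}\sum a_j\cos(\tilde\omega_j\cdot x+\vartheta_j)$ with $|a|=1$ form a compact family of nonconstant analytic functions. So (15) gives $H(r_0/2)\le2^dH(r_0/4)$ for some fixed $d\in\mathbb N+\frac12$.

For small $\varepsilon$ we claim the three-scale implication
$$H(2r)\le2^dH(r)\ \Longrightarrow\ H(r)\le2^dH(r/2).$$
Suppose it fails along a sequence $\varepsilon\to0$. Rescale and use the interior $C^{1,\beta}$ estimates [5], which are uniform for $p$ near $2$. We obtain a harmonic function with $H(1)=1$, $H(2)\le2^d$ and $H(\frac12)\le2^{-d}$. For this function $H(r)^2=\sum_{k\ge0}c_kr^{2k}$ with $c_k\ge0$. Hence $\sum c_k(4^{k-d}+4^{d-k}-2)\le0$, which is impossible because $d\notin\mathbb Z$.

So doubling holds at all smaller scales. Together with the $C^{1,\beta}$ estimate, this gives two facts about each dyadic subcube $Q'$ of $Q$.

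- The supremum of $|\nabla u|$ on each child of $Q'$ is at least $c\sup_{Q'}|\nabla u|$.
- On some descendant of a fixed generation $k_0$, we have $|\nabla u|\ge\frac12\sup_{Q'}|\nabla u|$.

Iteration gives $|\{|\nabla u|<c_2^{\,i}\}\cap Q|\le(1-8^{-k_0})^i|Q|$ for all $i\ge1$, with a fixed $c_2>0$. The lemma follows. ∎

**Proposition 9.** *For every $j$ and $t$,*
$$|\alpha_j(t)|\le2A(t)\exp\big(-\tfrac{c_0}2\operatorname{dist}(\varepsilon t,I_j)\big).$$

*Proof.* For $0<\iota<1$, put
$$\psi(\tau)=\max\{e^{-c_0\operatorname{dist}(\tau,I_j)/2},\iota\},\qquad\mathsf w=A\,\psi(\varepsilon t),\qquad M=\max\{1,\sup|\alpha_j|/\mathsf w\}<\infty.$$
It suffices to show $M\le2$ and let $\iota\to0$.

A tilde on $u$ or $\mathbf F$ denotes translation by $h_j$. Put $v=\tilde u-u$ and $z=e^{i\xi_j\cdot h_j}-1$. By Lemma 5, $\alpha_j[v]=z\alpha_j$ and $\alpha_i[v]=0$ for $i\ne j$. Moreover
$$\operatorname{div}(A^\varepsilon\mathbf a\nabla v)=\operatorname{div}(\tilde{\mathbf F}-\mathbf F),\qquad \mathbf a=\int_0^1|q_s|^\varepsilon\Big(I+\varepsilon\frac{q_s\otimes q_s}{|q_s|^2}\Big)ds,$$
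where $q_s=((1-s)\nabla u+s\nabla\tilde u)/A$.

*A linear bound for $v$.* We have $C\ge|q_s|\ge\frac12|s-s_*||q_0|$, where $s_*$ minimizes $|q_s|$ on $[0,1]$. By Lemma 8, for small $\varepsilon$ the matrices $\mathbf a$, $\mathbf a^{-1}$ and $\mathbf b=(\mathbf a-I)/\varepsilon$ are bounded in $L^{12}$ on unit balls.

For $\varepsilon t\notin I_j$, the function $\Theta$ is invariant under the translation. Hence $A^{-\varepsilon}|\tilde{\mathbf F}-\mathbf F|\le C|\varepsilon|M\mathsf w$ everywhere. The Hölder and Caccioppoli inequalities give
$$\|\nabla v\|_{L^{7/4}}\le C\|\mathbf a^{1/2}\nabla v\|_{L^2}\le C(\|v\|_{L^3}+M).$$

Write the equation as $\Delta v=\varepsilon f$, where
$$f=-\operatorname{div}(\mathbf b\nabla v)-\frac{A'}A(\mathbf a\nabla v)_t+\varepsilon^{-1}A^{-\varepsilon}\operatorname{div}_x(\tilde{\mathbf F}-\mathbf F)\tag{17}$$
and the subscript $t$ denotes the $t$-component. Put $v^0=\operatorname{Re}(z\alpha_je^{iX_j})$. Lemma 6 gives $\|v-v^0\|_{W^{1,3/2}}\le C\eta(\|v\|_{L^3}+M)$. Since $W^{1,3/2}\subset L^3$, we can absorb the first term on the right. With (13), this yields
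$$\|v-v^0\|_{W^{1,3/2}}\le C\eta M,\qquad|\alpha_j'+\alpha_j|\le C|\varepsilon|M\mathsf w.\tag{18}$$

*The growth rate of $\alpha_j$.* Let $\varepsilon t\notin I_j$, so that $b_j=0$. We insert (17) into (13). Here $o(1)$ denotes a quantity made uniformly small by choosing $\delta$, then $\eta$, then $\varepsilon$.

By (18), we may replace $\nabla v$ by $\operatorname{Re}(z\alpha_j\zeta e^{iX_j})$, where $\zeta=(-1,i\tilde\omega_j)$. By (2), (14), (15) and the $L^{12}$ bound, $\mathbf b$ is $o(1)$-close in mean to
$$\mathbf b^0=\log|q|\,I+\frac{q\otimes q}{|q|^2},\qquad q=(-Z_0,Z')\ \text{ with amplitudes }b.$$
The error from this second replacement carries the factor $z$, which cancels against the same factor in $\alpha_j[v]$. Its constant is therefore independent of the lattice.

The matrix $\mathbf b^0$ is independent of $X_j$. Since $\zeta\cdot\zeta=0$ and the law of $Z$ is invariant under $Z'\mapsto-Z'$, we have $\zeta\cdot(\mathbb E\mathbf b^0)\zeta=2\tilde g_j(b)$. So the three terms of (17) contribute $\tilde g_j(b)\alpha_j$, $\frac12\alpha_j$ and $d_j\alpha_j$, respectively, to $-z^{-1}\langle e^{-iX_j}\varphi*f\rangle$, with total error $o(1)M\mathsf w$.

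By (14), $A'/A=-1-\varepsilon(\lambda(b)+o(1))$. For $a_j=\alpha_j/A$ and $\tau=\varepsilon t\notin I_j$, we conclude that
$$\frac{da_j}{d\tau}=(r_j(b)+d_j)a_j+o(1)M\psi.$$
Integrate away from $I_j$, on which $|a_j|\le1$, and use (12). This gives $M\le1+o(1)M$, so $M\le2$. ∎

The support of $d_j$ is at distance at least $T/8$ from $I_j$. Hence
$$|\mathbf F|+|\operatorname{div}\mathbf F|\le C|\varepsilon|e^{-cT}A^{p-1},\qquad |D^k\mathbf F|\le C_ke^{-cT}A^{p-1}\quad\text{for all }k.\tag{19}$$
The second estimate follows by interpolation with the uniform bounds on all derivatives. The exponent $c$ does not depend on $k$.

## 7. Proof of Theorem 1

### Matching with planar solutions

We use the separable $p$-harmonic functions of Wolff [18],
$$U_\xi=e^{-\lambda_p|\xi|t}f_p(\xi\cdot x),\qquad\lambda_p=\frac p{2(p-1)}.$$
Here $f_p$ is smooth, even and $2\pi$-periodic, $f_p\to\cos$ as $p\to2$, and $\nabla U_\xi\ne0$.

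To verify this, substitute $e^{-t}f(x_1)$ into the equation and write $(f,f')=r(\cos\vartheta,-\sin\vartheta)$. One finds $\vartheta'=(1+\varepsilon)/(1+\varepsilon\sin^2\vartheta)$. By reflection symmetry, $f$ is periodic with period $\pi p/(p-1)$.

Let $(t_0,j)$ be $(0,1)$ or $((R+1)T/\varepsilon,\ell)$. Let $U$ be the multiple of $U_{\xi_j}$ for which $v=u-U$ has $\alpha_j[v](t_0)=0$. Use the weight
$$\mathsf w=A(t_0)\,e^{t_0-t+B|\varepsilon||t-t_0|},$$
where $B$ is large and is fixed before $\eta$. For $i\ne j$ we have $\alpha_i[v]=\alpha_i$, which is $O(e^{-cT}\mathsf w)$ by Proposition 9.

Since $|D^2U|\le C|\nabla U|$, we have $|\mathcal N(u)-\mathcal N(U)|\le|D^2v|+C|\nabla v|$ almost everywhere. With (19), this gives
$$\|\Delta v\|_{L^4}\le C|\varepsilon|(\|v\|_{W^{2,4}}+e^{-cT}).$$
Integrating (13) from $t_0$ gives $|\alpha_j[v]|\le CB^{-1}(\|v\|_{W^{2,4}}+e^{-cT})\mathsf w$. Lemma 6 now yields
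$$\|v\|_{W^{2,4}}\le C(B^{-1}+\eta)\|v\|_{W^{2,4}}+Ce^{-cT},$$
so $\|v\|_{W^{2,4}}\le Ce^{-cT}$. For large $T$, therefore, $u$ has no critical points in $|t-t_0|\le2$. By elliptic regularity and interpolation, $v/A(t_0)=O(e^{-cT})$ in every $C^k$ on $|t-t_0|\le1$.

This completes the choice of $\delta$, $\eta$ and $\varepsilon_0$. Fix $p$. From now on constants may depend on $p$.

### One block

At each of the two times $t_0$, use a cutoff $\chi(t)$ on a unit slab to replace $u$ by $U+\chi v$. Take $\chi=1$ on the side facing the other time and $\chi=0$ on the far side. Call the result $u_T$.

Write $\sigma(u)=|\nabla u|^\varepsilon\nabla u$. The $x$-means of $\sigma(u)_t$ and $\sigma(U)_t$ are constant in $t$ and tend to $0$ at $+\infty$, so they vanish. In the two slabs we may therefore define
$$\mathbf F_T=\sigma(u_T)-\chi(\sigma(u)-\mathbf F)-(1-\chi)\sigma(U)+\chi'\,\nabla_x\Delta_x^{-1}\big(\sigma(u)_t-\sigma(U)_t\big).$$
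Put $\mathbf F_T=\mathbf F$ between the slabs and $\mathbf F_T=0$ beyond them. Then $\Delta_pu_T=\operatorname{div}\mathbf F_T$, and $\mathbf F_T$ satisfies the second bound in (19). Near its support, $|\nabla u_T|\ge cA$ and $|D^ku_T|\le C_kA$.

After a translation in $t$ and multiplication by a constant, we have, with $T\le L_T\le CT$:

- $u_T=U_{\xi_-}$ for $t\le0$;
- $u_T$ is a nonzero multiple of $U_{\xi_+}$ for $t\ge L_T$;
- $|u_T|+|\nabla u_T|\le Ce^{-t/2}$ for $t\ge0$.

Here $(\xi_-,\xi_+)$ is $(\xi_1,\xi_\ell)$ if $\varepsilon>0$, and $(\xi_\ell,\xi_1)$ if $\varepsilon<0$. In both cases, $\kappa_\ell>\kappa_1$ and Lemma 5 give
$$\rho:=|\xi_+|/|\xi_-|>1,$$
and $\rho$ is independent of $T$. We absorb the forcing in two ways.

*Into a metric.* Near $\operatorname{supp}\mathbf F_T$, put $\nu=\nabla u_T/|\nabla u_T|$ and
$$\mathsf M=\exp\big(q\otimes\nu+\nu\otimes q-\tfrac23(q\cdot\nu)I\big),\qquad q\in\mathbb R^3.$$
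Then $\det\mathsf M=1$. The map $q\mapsto(\mathsf M\nu\cdot\nu)^{\varepsilon/2}\mathsf M\nu$ has the invertible derivative $I+\frac{1+2\varepsilon}3\nu\otimes\nu$ at $q=0$. By the implicit function theorem, we can choose $q$ so that
$$(\mathsf M\nabla u_T\cdot\nabla u_T)^{\varepsilon/2}\mathsf M\nabla u_T=\sigma(u_T)-\mathbf F_T.$$
Put $\mathsf M=I$ elsewhere. The right side is divergence free, so $u_T$ is $p$-harmonic for $\mathsf g_T=\mathsf M^{-1}$. Moreover $\|\mathsf g_T-I\|_{C^k}\le C_ke^{-cT}$.

*Into a potential.* Between the slabs, take $V_T=\operatorname{div}\mathbf F/(|u|^{p-2}u)$. By (16) and (19), it is smooth and $O(e^{-cT})$ in every $C^k$.

In a slab, normalize $A(t_0)=1$. The nodal set of $u_T$ is a smooth surface on which $\nabla_xu_T\neq0$. Near it, use coordinates $r=u_T$ and $y$ on the surface, with horizontal $r$-lines.

By ellipticity we can choose $v_2(y),v_3(y),\dots$ successively so that $\Delta_p(u_T+\sum_{i\ge2}v_ir^i)$ vanishes formally at $r=0$. Indeed, $v_i$ first enters the coefficient of $r^{i-2}$, with the factor $i(i-1)(p-1)|\nabla u_T|^p$. Each $v_i$ vanishes unless $t\in\operatorname{supp}\chi'$, and $e^{cT}v_i$ is bounded in every $C^k$ uniformly in $T$.

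Sum the series by Borel's lemma, with cutoff radii independent of $T$. The corrected $u_T$ has the same nodal set. Now $\Delta_pu_T$ vanishes to infinite order on that set and is $O(e^{-cT})$ in every $C^k$. Thus $V_T=\Delta_pu_T/(|u_T|^{p-2}u_T)$ is smooth, and $\|V_T\|_{C^k}\le C_ke^{-cT}$.

### The cascade

Take $i_0$ large and put
$$T_i=(i+i_0)^2,\qquad t_0=0,\qquad t_{i+1}=t_i+\rho^{-i}L_{T_i}.$$
Then $t_\infty=\lim t_i$ is finite. Set $u=U_{\xi_-}$ for $t\le0$, and
$$u(t,x)=K_i\,u_{T_i}\big(\rho^i(t-t_i),\,\rho^iO_ix\big)\qquad(t_i\le t\le t_{i+1}).$$
Here $K_0=1$ and $O_0=I$. The remaining constants $K_i\ne0$ and rotations $O_i$ are chosen so that consecutive blocks meet in the same planar solution. This is possible by the definition of $\rho$. Set $u=0$ for $t\ge t_\infty$.

We have $|K_{i+1}|\le Ce^{-T_i/2}|K_i|$, so $u$ and $\nabla u$ tend uniformly to zero as $t\uparrow t_\infty$. Thus $u\in C^1(\mathbb R^3)$. By Lemma 8 and the behaviour in the slabs, $\nabla u\ne0$ almost everywhere in $t<t_\infty$. So the support of $u$ is exactly $\{t\le t_\infty\}$.

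Rescale the coefficients with the blocks, and put $\mathsf g=I$ and $V=0$ outside $0\le t<t_\infty$. On block $i$,
$$|D^k(\mathsf g-I)|\le C_k\rho^{ik}e^{-c(i+i_0)^2},\qquad|D^kV|\le C_k\rho^{i(k+p)}e^{-c(i+i_0)^2}.$$
For every $k$ these bounds tend to zero as $i\to\infty$. So $\mathsf g$ and $V$ are $C^\infty$ across $t=t_\infty$, and $\mathsf g-I$ and $V$ are small in any given $C^k$ when $i_0$ is large.

Finally, the flux is continuous and vanishes on $t=t_\infty$, so the equation holds weakly across that plane. This proves (a) and (b). ∎
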